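\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Fin}{F^{\mathrm{in}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\newtheorem{notation}{Notation}

\title{On the Mean Field Limit for Arbitrarily Small Charges\\ Coupled to the Maxwell Field in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the relativistic Vlasov--Maxwell system in two space dimensions from the deterministic dynamics of $N$ rigid charges and their electromagnetic field, with retardation, radiation and self-interaction included. The radius $r$ of the charges may be $N^{-A}$ with $A$ arbitrarily large, and more generally $\exp(-o(\log^2N))$. It can thus lie below every distance at which two charges are expected to meet. For independent initial data, and on any bounded time interval on which the limiting solution is regular, all trajectories stay within $N^{-1/2}\exp(C\sqrt{\log(1/r)})$ of the Vlasov characteristics with high probability. The fields converge locally in the energy norm at the same rate, and propagation of molecular chaos follows. The proof rests on a Gronwall estimate for the total variation of the momentum errors, together with a virial estimate for charges that travel side by side.
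\end{abstract}

\section{Introduction}

A collisionless plasma of one species in the plane is described by a density $k_t(q,p)$ on $\R^2\times\R^2$ and a field $F=(E,B)$ with values in $\R^2\times\R$. We write
\[
v(p)=\frac{p}{\sqrt{1+|p|^2}}\;,\qquad L(v)F=E+B\,(v_2,-v_1)
\]
for the velocity and the Lorentz force. The Vlasov--Maxwell system consists of
\begin{equation}\label{vlasov}
\partial_tk+v(p)\cdot\nabla_qk+L(v(p))F\cdot\nabla_pk=0
\end{equation}
and of Maxwell's equations
\begin{equation}\label{maxwell}
\partial_tE=(\partial_2B,-\partial_1B)-j\;,\qquad \partial_tB=\partial_2E_1-\partial_1E_2\;,\qquad \operatorname{div}E=\rho
\end{equation}
with the sources $\rho=\int k\,dp$ and $j=\int v(p)k\,dp$. The global classical theory of this system is due to Glassey and Schaeffer \cite{GS}; see also \cite{LS}.

We want to obtain \eqref{vlasov}--\eqref{maxwell} from the motion of $N$ individual charges. The self-force on a point charge is undefined, so the charges are given a radius $r$. This is the Abraham model \cite{Spohn}. The question is whether $r$ can be taken so small that it has no influence on the encounters between different charges.

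For instantaneous forces, the corresponding question about the cut-off has a long history. Lipschitz forces were treated in \cite{BH,Dob} and mildly singular ones in \cite{HJ}. Boers and Pickl \cite{BP} introduced a Gronwall argument for typical initial data, which reaches forces just below the Coulomb singularity in three dimensions with cut-off $N^{-1/3}$. They named the Vlasov--Maxwell system as a further goal of their approach. The Coulomb force itself was treated with cut-offs $N^{-1/3+\varepsilon}$, $N^{-7/18+\varepsilon}$ and $N^{-5/12+\varepsilon}$ in \cite{LP,Grass,FP3}, and the planar Coulomb force with a polynomially small cut-off in \cite{FP2}. Very recently the cut-off has been removed altogether, by Duerinckx and Jabin in the plane \cite{DJ1,DJ2} and by He and Lin in three dimensions for short times \cite{HL1,HL2}.

Much less is known when the field has its own degrees of freedom. Charges of fixed radius lead to regularized limit equations \cite{EKR,Golse}. Lazarovici \cite{Laz} obtained the three-dimensional Vlasov--Maxwell system itself for $r=N^{-\gamma}$ with $\gamma<1/12$, so that each charge overlaps with very many others. The methods without cut-off quoted above use the Liouville equation, or volume estimates for the Newtonian flow. Once the field is present, the particles alone obey no closed Liouville equation.

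Here we show that in the plane no polynomial lower bound on $r$ is needed. To our knowledge this is the first derivation of the Vlasov--Maxwell system, in a dimension greater than one, from deterministic charges that are smaller than their mutual distances. Three things have to be controlled. The force in a close encounter can be as large as $1/(Nr)$. The resulting acceleration is radiated to all other charges, so the equations of motion contain delayed derivatives of the highest order. Finally, two charges with almost equal positions and velocities may stay close for a long time.

We deal with the first two points by measuring the error in the force in $L^1$ with respect to time. In this norm an encounter costs only a factor $\log(1/r)$, however close it is, and radiation is transmitted without loss of derivatives. The third point is settled by repulsion: charges with equal velocities accelerate away from each other along the line joining them, even at relativistic speed.

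Several ingredients come from earlier work. The stopped comparison with independent characteristics is that of \cite{BP}. Weighting positions against momenta by the square root of a logarithm is an idea of \cite{LP}. Estimating encounters through their impulse goes back to \cite{HJ,Grass,FP2}, and the splitting into velocity and acceleration fields is used in \cite{Laz}. Our virial multipliers are of Morawetz type \cite{Mor}. Repulsion within small groups of particles is also exploited in \cite{HL1}.

We now describe the two dynamics precisely.

\begin{defn}\label{model}
\begin{itemize}
\item[(a)] Let $\chi\geq0$ be smooth, radial, non-increasing, supported in the unit disc and of integral one, and put $\chi_r=r^{-2}\chi(\cdot/r)$. We always assume $N\geq2$ and $0<r\leq N^{-1/2}$, and we set
\[
\Lambda=\log(1/r)\;.
\]
The field of a unit point charge with constant velocity $u$, $|u|<1$, at displacement $z$ from the charge is $S_u=(E_u,B_u)$, where
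\begin{equation}\label{soliton}
E_u(z)=\frac{\sqrt{1-|u|^2}\;z}{2\pi\big((1-|u|^2)|z|^2+(u\cdot z)^2\big)}\;,\qquad B_u=u_1E_{u,2}-u_2E_{u,1}\;.
\end{equation}

\item[(b)] Let $T>0$ and let $k_0$ be a bounded probability density with compact support. Let $\Fin$ solve \eqref{maxwell} with $\rho=0$ and $j=0$. Let $(k,F)$ solve \eqref{vlasov}--\eqref{maxwell} on $[0,T]$ with initial data $k_0$ and
\[
F(0)=\Fin(0)+\int S_{v(p)}(\cdot-q)\,k_0(q,p)\,dq\,dp\;.
\]
We assume that $F$ and $\Fin$ are bounded and Lipschitz continuous on $[0,T]\times\R^2$. Thus $k_t$ is the image of $k_0$ under the volume preserving flow $\varphi_t$ of
\[
\dot{\bar q}=v(\bar p)\;,\qquad \dot{\bar p}=L(v(\bar p))F(t,\bar q)\;.
\]

\item[(c)] For $X=(x_1,\dots,x_N)\in\R^{4N}$ the microscopic dynamics is
\begin{equation}\label{micro}
\dot q_i=v_i:=v(p_i)\;,\qquad \dot p_i=L(v_i)\,(\chi_r*F^N)(t,q_i)\;,\qquad (q_i,p_i)(0)=x_i\;.
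\end{equation}
Here $F^N$ solves \eqref{maxwell} with
\[
\rho=\frac1N\sum_i\chi_r(\cdot-q_i)\;,\qquad j=\frac1N\sum_iv_i\,\chi_r(\cdot-q_i)\;,
\]
and each charge initially carries its comoving field:
\[
F^N(0)=\Fin(0)+\frac1N\sum_i\big(\chi_r*S_{v_i(0)}\big)(\cdot-q_i(0))\;.
\]
We write $\Psi^N_t(X)=(q_i(t),p_i(t))_{i\leq N}$.

\item[(d)] The comparison dynamics is $\Phi^N_t(X)=(\varphi_t(x_i))_{i\leq N}=(\bar q_i(t),\bar p_i(t))_{i\leq N}$. We put $\bar v_i=v(\bar p_i)$.
\end{itemize}
\end{defn}

\begin{rmk}
The form of $F(0)$ in (b) is no restriction. For smooth data satisfying Gauss's law it simply defines $\Fin(0)$. The microscopic system has a unique global solution, which depends continuously on $X$. Indeed, by Duhamel's formula $\chi_r*F^N$ is a given smooth function plus time integrals of smooth bounded kernels along the trajectories. So \eqref{micro} is a Volterra system with bounded Lipschitz right-hand side.
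\end{rmk}

\begin{notation}
The initial configuration $X$ has law $\PP=k_0^{\otimes N}$, and there is no other randomness. By $|\cdot|_\infty$ we denote the maximum over the particles of the Euclidean norm in $\R^4$.
\end{notation}

Our main result concerns the trajectories.

\begin{thm}\label{thm1}
In the setting of Definition \ref{model} there is a constant $C_1$, independent of $N$ and $r$, such that
\[
\PP\Big(\sup_{0\leq t\leq T}\big|\Psi^N_t(X)-\Phi^N_t(X)\big|_\infty>N^{-1/2}e^{C_1\sqrt\Lambda}\Big)\leq N^{-1}e^{C_1\sqrt\Lambda}\;.
\]
\end{thm}

If $\log(1/r)=o(\log^2N)$, then $e^{C_1\sqrt\Lambda}=N^{o(1)}$. This covers $r=N^{-A}$ for every $A\geq1/2$. The fields converge at the same rate.

\begin{thm}\label{thm2}
In the setting of Definition \ref{model} there is a constant $C_2$, independent of $N$ and $r$, such that for every $t\in[0,T]$ and every unit disc $U\subset\R^2$
\[
\PP\Big(\|F^N(t)-F(t)\|_{L^2(U)}>N^{-1/2}e^{C_2\sqrt\Lambda}\Big)\leq N^{-1}e^{C_2\sqrt\Lambda}\;.
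\]
\end{thm}

\begin{defn}
For probability measures $\mu,\nu$ on a Euclidean space, let $d_L(\mu,\nu)$ be the supremum of $|\int g\,d\mu-\int g\,d\nu|$ over all $1$-Lipschitz functions $g$ with $|g|\leq1$.
\end{defn}

\begin{cor}\label{cor1}
Let $K^{(m)}_t$ be the law of the first $m$ particles of $\Psi^N_t(X)$. For $1\leq m\leq N$,
\[
\sup_{0\leq t\leq T}d_L\big(K_t^{(m)},k_t^{\otimes m}\big)\leq3\sqrt m\,N^{-1/2}e^{C_1\sqrt\Lambda}\;.
\]
\end{cor}

\begin{rmk}
The probability that two of the $N$ characteristics come within distance $2r$ during $[0,T]$ is $O(N^2r)$, as one sees on a time grid of mesh $r$. For $r\ll N^{-2}$ one therefore expects that no two charges ever touch, so that the radius serves only to define the self-force. We neither prove nor use this. Our estimates allow every encounter to be head-on.
\end{rmk}

\begin{rmk}
The theorems concern one species in the plane. They do not settle the three-dimensional problem, in which an encounter costs a power of $1/r$ instead of a logarithm. Nor do they reach the largest conceivable range of radii. The electromagnetic mass of a charge is of order $\Lambda/N$ times its bare mass, so the limit should fail when $\Lambda$ is of order $N$. The range between $\log^2N$ and $N$ remains open.
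\end{rmk}

\section{Proof of Theorem \ref{thm1}}\label{s2}

\begin{notation}
The letters $c,C$, and the constants implied by $\lesssim$, may depend on $T$, $\chi$, $k_0$ and the bounds on $F$ and $\Fin$. They do not depend on $N$, on $r$, or on the number $M\geq1$ below, which is chosen at the end of this section. Put
\[
\lambda=M\sqrt\Lambda\;,\qquad G=e^{2\lambda(T+1)}\;,
\]
\[
d_0=G^2N^{-1/2}\;,\qquad d(t)=d_0e^{\lambda t}\;,\qquad \delta=G^3N^{-1/2}\;.
\]
We often write $d$ for $d(t)$. The function $\psi_r=\chi_r*\chi_r$ is radial, non-increasing and supported in the disc of radius $2r$.
\end{notation}

Both theorems are empty when their right-hand sides exceed one. By taking $C_1$ and $C_2$ large in terms of $M$, we may therefore assume that $G^{100}\leq N$ and that $N$ is as large as we wish in terms of $M$. Since $\log N\leq2\Lambda$, we have $G\geq e^{\sqrt{\log N}}$ and $G\geq\Lambda$. Moreover
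\begin{equation}\label{scales}
2r\leq d_0\;,\qquad \frac\Lambda N\leq d_0\;,\qquad \frac1{Nd_0}\leq d_0\;,
\end{equation}
and the three numbers $\delta$, $\lambda^{-1}$ and $\lambda^2d(T)/\delta$ are as small as we wish.

We measure the distance between the two dynamics by the total variation of the momentum errors.

\begin{defn}
Let
\[
W_i(t)=\int_0^t|\dot p_i-\dot{\bar p}_i|\,dt'\;,\qquad
J_t=\min\Big\{1,\ \sup_{0\leq t'\leq t}\max_i\frac{W_i(t')}{\lambda d(t')}\Big\}\;.
\]
Let $t_*$ be the first time at which $J_t=1$, and $t_*=T$ if there is no such time.
\end{defn}

For $t\leq t_*$ and all $i$ we have, using $|Dv|\leq1$,
\begin{equation}\label{boot}
|v_i-\bar v_i|\leq|p_i-\bar p_i|\leq\lambda d\;,\qquad |q_i-\bar q_i|\leq d\;,\qquad
\int_0^t|\dot v_i-\dot{\bar v}_i|\,dt'\lesssim\lambda d(t)\;.
\end{equation}
In particular all speeds are bounded by a constant $v_*<1$, and $\int_0^{t_*}|\dot v_i|\,dt\lesssim1$.

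\begin{lem}\label{main}
If $M$ is large enough, then $\PP(J_T=1)\lesssim G^{24}/N$.
\end{lem}

If $J_T<1$, then \eqref{boot} gives $|\Psi^N_t-\Phi^N_t|_\infty\leq(1+\lambda)d(T)\leq\delta$ on $[0,T]$. Hence the lemma implies Theorem \ref{thm1}. Its proof occupies the rest of this section. We first express the field through the trajectories and remove three unlikely sets of initial data. All later estimates are deterministic.

\paragraph{The field of a trajectory.}
We extend $q_i$ and $\bar q_i$ to negative times by uniform motion with velocity $v_i(0)$. The two extensions coincide.

Let $\gamma$ be a planar path with Lipschitz velocity and $|\dot\gamma|\leq v_*$, which is uniform for negative times. Given $(t,y)$ and $\zeta\in\R$, define the retarded time $s$ and the vector $Y\in\R^3$ by
\[
Y=(y-\gamma(s),\zeta)\;,\qquad t-s=R:=|Y|\;.
\]
Put $n=Y/R$, $u=\dot\gamma(s)$ and $a=\ddot\gamma(s)$. The three-dimensional Li\'enard--Wiechert field \cite{Spohn} of the path $(\gamma,0)$ at the point $(y,\zeta)$ is
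\[
\mathbf E=\frac{(1-|u|^2)(n-u)}{4\pi(1-n\cdot u)^3R^2}+\frac{n\times((n-u)\times a)}{4\pi(1-n\cdot u)^3R}\;,\qquad \mathbf B=n\times\mathbf E\;.
\]
We write $(\mathbf E_1,\mathbf E_2,\mathbf B_3)=V(Y,u)+A(Y,u)a$. The functions $V$ and $A$ are smooth for $Y\neq0$ and $|u|<1$, and homogeneous in $Y$ of degree $-2$ and $-1$. Integrating the three-dimensional Maxwell equations in $\zeta$ shows that
\[
\FF[\gamma](t,y)=\int_\R\big(V(Y,u)+A(Y,u)a\big)\,d\zeta
\]
solves \eqref{maxwell} for a unit point charge on $\gamma$. For uniform motion the integral equals $S_u(y-\gamma(t))$. Uniqueness for the linear Maxwell equations now gives
\begin{equation}\label{rep}
F^N=\Fin+\frac1N\sum_j\chi_r*\FF[q_j]\;,\qquad F=\Fin+\mathbb E\,\FF[\bar q_1]\;,
\end{equation}
the second identity for every $t$ and almost every $y$.

We record three elementary facts. First, let $D=|(y-\gamma(t),\zeta)|$. Then $|R-D|\leq v_*R$, so that
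\begin{equation}\label{RD}
D/2\leq R\leq D/(1-v_*)\;.
\end{equation}
Second, let $(s',Y')$ belong to another pair $(\gamma',y')$, with the same $t$ and $\zeta$. The function $\sigma\mapsto t-\sigma-|(y-\gamma(\sigma),\zeta)|$ vanishes at $s$ and decreases at a rate of at least $1-v_*$. Evaluating it at $s'$ gives
\begin{equation}\label{shift}
|s-s'|+|Y-Y'|\lesssim|y-y'|+|\gamma(s')-\gamma'(s')|\;.
\end{equation}
Third, if $|Y|$ and $|Y'|$ are both comparable to $D$, homogeneity gives
\begin{equation}\label{lip}
|V(Y,u)-V(Y',u')|+\frac{|A(Y,u)-A(Y',u')|}D\lesssim\frac{|Y-Y'|}{D^3}+\frac{|u-u'|}{D^2}\;.
\end{equation}

Let $\bar a_j=\dot{\bar v}_j$. This function is bounded, Lipschitz on $[0,T]$, and zero for negative times. We split $\FF[q_j]=\FF_j^\circ+\FF_j^{\mathrm{rad}}$, where
\begin{align*}
\FF_j^\circ&=\int_\R\big(V(Y,v_j(s))+A(Y,v_j(s))\,\bar a_j(s)\big)\,d\zeta\;,\\
\FF_j^{\mathrm{rad}}&=\int_\R A(Y,v_j(s))\,\big(\dot v_j(s)-\bar a_j(s)\big)\,d\zeta\;,
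\end{align*}
and $s,Y$ refer to the true path $q_j$. The terms containing $A$ vanish unless $s\geq0$, and then $R\leq T$. Hence \eqref{RD} yields
\begin{equation}\label{point}
|\FF_j^\circ(t,y)|\lesssim\frac1{|y-q_j(t)|}\quad(t\leq t_*)\;,\qquad
|\FF[\bar q_j](t,y)|\lesssim\frac1{|y-\bar q_j(t)|}\quad(t\leq T)\;.
\end{equation}

\paragraph{Typical configurations.}
The sampling error of the field generated by the distant characteristics is
\[
\Delta(t,y)=\Big|\frac1N\sum_j\one_{\{|y-\bar q_j(t)|>4d(t)\}}\FF[\bar q_j](t,y)-(F-\Fin)(t,y)\Big|\;.
\]

\begin{defn}
For a constant $C_0$, define $\A,\B,\C\subset\R^{4N}$ as follows.
\begin{itemize}
\item $X\in\A$ if, for some $t\in[-1,T]$, some disc of radius $d_0$ contains more than $C_0Nd_0^2$ of the points $\bar q_j(t)$.
\item $X\in\B$ if $\int_0^T\big(\Delta(t,\bar q_i(t))-C_0d(t)\big)_+\,dt>d_0$ for some $i$.
\item $X\in\C$ if there are distinct $i,j,l$ with $|x_i-x_j|\leq\delta$ and $|x_i-x_l|\leq\delta$.
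\end{itemize}
Two particles $i\neq j$ with $|x_i-x_j|\leq\delta$ are called \emph{partners}.
\end{defn}

\begin{lem}\label{prob}
If $C_0$ is large enough, then $\PP(\A\cup\B\cup\C)\lesssim G^{24}/N$. Moreover, for every $t$ and almost every $y$,
\begin{equation}\label{bern}
\PP\big(\Delta(t,y)>C_0d(t)\big)\leq C\exp(-cG^4/\log N)\;.
\end{equation}
\end{lem}

\begin{proof}
For $t\in[-1,T]$ the points $\bar q_j(t)$ are independent and lie in a fixed disc. Their common density is bounded uniformly in $t$.

Take a grid of mesh $d_0$ in time and space. If $X\in\A$, then at some grid time a disc of radius $4d_0$ around some grid point contains more than $C_0Nd_0^2$ points. Chernoff's bound and $Nd_0^2=G^4$ give $\PP(\A)\lesssim N^2e^{-cG^4}$.

By \eqref{point}, the summands in $\Delta(t,y)$ are bounded by $C/d_0$ and have second moments at most $C\log N$. By \eqref{rep} and \eqref{point}, their mean differs from $(F-\Fin)(t,y)$ by at most $Cd$. Bernstein's inequality, applied with deviation $d_0$, proves \eqref{bern}.

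The same bound holds for $y=\bar q_i(t)$. To see this, condition on $x_i$; the summand $j=i$ vanishes, which changes the mean by $O(1/N)$. Since always $\Delta\lesssim1/d_0$, Markov's inequality and a sum over $i$ give $\PP(\B)\lesssim N^2\exp(-cG^4/\log N)$. As $G\geq e^{\sqrt{\log N}}$, both $\PP(\A)$ and $\PP(\B)$ are at most $1/N$.

Finally, $\PP(\C)\lesssim N^3\delta^8=G^{24}/N$.
\end{proof}

\emph{From now on $X\notin\A\cup\B\cup\C$ and $t\leq t_*$.} Each particle then has at most one partner.

For $g\geq0$ put $g^\sharp(y)=\sup_{|y'-y|\leq d_0}g(y')$. The value $g(\bar q_j)$ is at most the average of $g^\sharp$ over the disc of radius $d_0$ around $\bar q_j$. Since $X\notin\A$, it follows that
\begin{equation}\label{count}
\frac1N\sum_jg(\bar q_j(t))\lesssim\int_{|y|\leq C}g^\sharp(y)\,dy\;.
\end{equation}
This holds for negative $t\geq-1$ as well.

For a pair $i,j$ we write
\[
z=q_i-q_j\;,\qquad w=v_i-v_j\;,\qquad \bar z=\bar q_i-\bar q_j\;,\qquad \bar w=\bar v_i-\bar v_j\;.
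\]
The characteristics have bounded momenta and solve a Lipschitz equation. Hence on $[-1,T]$
\begin{equation}\label{bilip}
c|x_i-x_j|\leq|\bar z|+|\bar w|\leq C|x_i-x_j|\;,\qquad |\dot{\bar w}|\lesssim|\bar z|+|\bar w|\;.
\end{equation}

\paragraph{Radiation and self-interaction.}
The next lemma shows that the radiation received along a trajectory is controlled by the total variation of the velocity of its source. No bound on the size of the acceleration is needed.

\begin{lem}\label{rad}
For all $i,j$, including $i=j$,
\begin{equation}\label{quasi}
\int_0^t\big|(\psi_r*\FF[q_j])(t',q_i(t'))-(\psi_r*S_{v_j(t')})(z(t'))\big|\,dt'\lesssim\Lambda\;.
\end{equation}
Furthermore, for every $i$,
\begin{equation}\label{radsum}
\frac1N\sum_j\int_0^t\big|(\psi_r*\FF_j^{\mathrm{rad}})(t',q_i(t'))\big|\,dt'\lesssim\frac\Lambda\lambda\,d(t)\;.
\end{equation}
\end{lem}

\begin{proof}
For $|\xi|\leq2r$ and $\zeta\neq0$ put $D(\sigma)=|(z(\sigma)-\xi,\zeta)|$. This is a $2$-Lipschitz function of $\sigma$. Since $\psi_r\lesssim r^{-2}$, we have for every $\sigma$
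\begin{equation}\label{loglem}
\iint\psi_r(\xi)\min\Big\{\frac1{D(\sigma)},\frac T{D(\sigma)^2}\Big\}\,d\zeta\,d\xi
\lesssim\int\psi_r(\xi)\log\Big(2+\frac T{|z(\sigma)-\xi|}\Big)\,d\xi\lesssim\Lambda\;.
\end{equation}
Let $s$ and $R$ be the retarded data of the path $q_j$ at time $t'$ and at the point $(q_i(t')-\xi,\zeta)$. We claim that for every integrable $g\geq0$ which vanishes at negative times,
\begin{equation}\label{transfer}
\int_0^t\!\iint\psi_r(\xi)\frac{g(s)}R\,d\zeta\,d\xi\,dt'\lesssim\Lambda\int_0^{t-(|z(t)|-2r)_+/4}g(s)\,ds\;.
\end{equation}
For fixed $\xi$ and $\zeta$,
\[
\frac{ds}{dt'}=\frac{1-n\cdot v_i(t')}{1-n\cdot v_j(s)}\geq\frac{1-v_*}2\;,
\]
so $s$ can replace $t'$ as the variable of integration. For $s\geq0$ we have $D(s)\leq R+v_*(t'-s)\leq2R\leq2T$. Also $R\leq t-s$, so that
\[
|z(t)|-2r\leq D(s)+2(t-s)\leq4(t-s)\;.
\]
Fubini's theorem and \eqref{loglem} now give \eqref{transfer}.

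Take $g=|\dot v_j-\bar a_j|$. By \eqref{boot}, and since $\lambda d\leq1$, the right-hand side of \eqref{transfer} is at most $C\Lambda\lambda d(t)e^{-\lambda|\bar z(t)|/4}$. By \eqref{count}, the average of the exponential over $j$ is at most $C\lambda^{-2}$. This proves \eqref{radsum}.

With $g=|\dot v_j|$, inequality \eqref{transfer} bounds the contribution of $A$ to \eqref{quasi}. For the contribution of $V$, we compare $q_j$ with its tangent line at time $t'$, whose field is $S_{v_j(t')}$. By \eqref{RD}, both retarded times lie in
\[
I=[t'-D(t')/(1-v_*),\,t']\;.
\]
Put $\omega=\int_I|\dot v_j|$. On $I$ the two paths differ by at most $CD(t')\omega$, and their velocities by at most $\omega$. By \eqref{shift} and \eqref{lip}, the two values of $V$ differ by at most $C\omega/D(t')^2$.

If $\sigma\in I$, then $D(t')\geq c(D(\sigma)+t'-\sigma)$. Therefore
\[
\int_0^t\frac{\omega}{D(t')^2}\,dt'\lesssim\int_0^t|\dot v_j(\sigma)|\min\Big\{\frac1{D(\sigma)},\frac T{D(\sigma)^2}\Big\}\,d\sigma\;.
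\]
Integrating in $\xi$ and $\zeta$ and using \eqref{loglem} completes the proof.
\end{proof}

\paragraph{Distant charges and passing charges.}

\begin{lem}\label{far}
If $|y-\bar y|\leq2d$, then
\[
\frac1N\sum_{j:\,|\bar y-\bar q_j(t)|>4d}\big|\FF_j^\circ(t,y)-\FF[\bar q_j](t,\bar y)\big|\lesssim(\Lambda+\lambda)d\;.
\]
\end{lem}

\begin{proof}
Fix such a $j$ and put $b=|\bar y-\bar q_j(t)|$ and $D=(b^2+\zeta^2)^{1/2}$. Let $(s,Y)$ and $(\bar s,\bar Y)$ be the retarded data of $(q_j,y)$ and $(\bar q_j,\bar y)$. The vectors $y-q_j(t)$ and $\bar y-\bar q_j(t)$ differ by at most $3d$, and $b>4d$. So $|Y|$ and $|\bar Y|$ are comparable to $D$. By \eqref{boot} and \eqref{shift},
\[
|s-\bar s|+|Y-\bar Y|\lesssim d\;,\qquad |v_j(s)-\bar v_j(\bar s)|\lesssim\lambda d\;,
\]
\[
|\bar a_j(s)-\bar a_j(\bar s)|\lesssim d+\one_{\{|\bar s|\leq Cd\}}\;.
\]
The indicator accounts for the jump of $\bar a_j$ at time zero. The terms containing $A$ vanish unless $D\lesssim1$. By \eqref{lip}, the two integrands therefore differ by at most a constant times
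\[
\frac d{D^3}+\frac{\lambda d}{D^2}+\frac{\one_{\{|\bar s|\leq Cd\}}}D\;.
\]
Integration in $\zeta$ turns the first two terms into $C(d/b^2+\lambda d/b)$. By \eqref{count}, their average over $j$ is at most $C(d\log N+\lambda d)$.

Suppose that $|\bar s|\leq Cd$. Then $|\bar Y|=t-\bar s$ and $D>4d$ imply $D\geq c(t+d)$. Moreover, the point $(\bar y-q_j(0),\zeta)$ lies within distance $2Cd$ of the sphere of radius $t$ around the origin of $\R^3$. A shell of thickness $O(d)$ around this sphere has volume $O((t+d)^2d)$. So \eqref{count}, applied at time zero, bounds the contribution of the third term by $C(t+d)d\lesssim d$.
\end{proof}

For charges closer than $4d$ we do not compare the two dynamics. We use only that such charges pass each other quickly, unless they are partners.

\begin{lem}\label{near}
Fix $i$, and let $\sum'$ run over all $j\neq i$ that are not partners of $i$. Then
\[
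\frac1N{\sum_j}'\int_0^t\frac{\one_{\{|\bar z|\leq4d\}}}{|z|+r}\,dt'\lesssim\frac\Lambda\lambda\,d(t)\;.
\]
\end{lem}

\begin{proof}
Fix $j$, and let $t_0\in[0,t]$ satisfy $|\bar z(t_0)|\leq4d(t_0)$. By \eqref{bilip}, $\omega:=|\bar w(t_0)|\geq c\delta$. Put
\[
\ell=d(t_0)/\omega\;,\qquad I=[t_0-\ell,t_0]\;.
\]
Since $\lambda d(T)/\delta$ is small, we have $\ell\leq1/\lambda$. On $I$, \eqref{bilip} gives $|\bar w-\bar w(t_0)|\leq C\ell\omega\leq\omega/4$, and \eqref{boot} gives $|w-\bar w|\leq\omega/4$.

The component of $z$ in the direction of $\bar w(t_0)$ thus increases on $I$ with speed at least $\omega/2$. It stays in an interval of length at most one. Hence
\[
\int_I\frac{dt'}{|z|+r}\lesssim\frac\Lambda\omega=\frac{\Lambda\ell}{d(t_0)}
\leq\Lambda\int_I\frac{\one_{\{|\bar z|\leq17d\}}}{d(t')}\,dt'\;.
\]
The last step uses $d(t')\leq d(t_0)$ and $|\bar z|\leq6d(t_0)\leq17d(t')$ on $I$.

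Start with the largest admissible $t_0$, continue with the largest admissible time not exceeding $t_0-\ell$, and so on. This covers all times in $[0,t]$ at which $|\bar z|\leq4d$ by finitely many intervals with disjoint interiors, all contained in $[-1/\lambda,t]$. By \eqref{count}, at each of these times at most $CNd^2$ indices $j$ satisfy $|\bar z|\leq17d$. The left-hand side of the lemma is therefore at most $C\Lambda\int_{-1/\lambda}^td(t')\,dt'$.
\end{proof}

We can now bound the whole force error, except for the direct action of a partner. Define
\[
P_i=\frac1NL(v_i)\,(\psi_r*S_{v_j})(q_i-q_j)
\]
if $i$ has the partner $j$, and $P_i=0$ if it has none. Put $e_i=\dot p_i-\dot{\bar p}_i-P_i$.

\begin{lem}\label{error}
For all $i$, $\displaystyle\int_0^t|e_i|\,dt'\lesssim\Big(\frac\Lambda\lambda+1\Big)d(t)$.
\end{lem}

\begin{proof}
Insert \eqref{rep} into \eqref{micro}. Replacing $L(\bar v_i)$ by $L(v_i)$ in $\dot{\bar p}_i$ costs $C\lambda d$. Replacing $(\chi_r*\Fin)(t,q_i)$ by $\Fin(t,\bar q_i)$ costs $Cd$. It remains to compare
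\[
\frac1N\sum_j(\psi_r*\FF[q_j])(t,q_i)\qquad\text{with}\qquad(F-\Fin)(t,\bar q_i)\;.
\]

Since $S_u$ is odd, $(\psi_r*S_u)(0)=0$. By \eqref{quasi}, the term $j=i$ therefore has time integral at most $C\Lambda/N\leq Cd_0$. By the same estimate, the term of the partner yields $P_i$, up to an error of the same size.

For all other $j$ we use $\FF[q_j]=\FF^\circ_j+\FF^{\mathrm{rad}}_j$. The radiation terms are bounded by \eqref{radsum}. For the terms with $|\bar z|\leq4d$, inequality \eqref{point} gives
\[
|(\psi_r*\FF_j^\circ)(t,q_i)|\lesssim\frac1{|z|+r}\;,
\]
and Lemma \ref{near} applies.

In the terms with $|\bar z|>4d$ we replace $(\psi_r*\FF_j^\circ)(t,q_i)$ by $\FF[\bar q_j](t,\bar q_i)$. Lemma \ref{far}, with $y=q_i-\xi$ and $\bar y=\bar q_i$, bounds the cost by $C(\Lambda+\lambda)d$. The resulting sum differs from $(F-\Fin)(t,\bar q_i)$ by at most $\Delta(t,\bar q_i)+C/(Nd_0)$, where the second term accounts for the omitted partner.

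We integrate these bounds in time, using $X\notin\B$, \eqref{scales} and $\int_0^td(t')\,dt'\leq d(t)/\lambda$.
\end{proof}

\paragraph{Partners.}
The force between partners may be large for a long time, as far as the estimates above can tell. We now use its sign. Put
\[
\kappa(z)=\frac{|z|}{N(|z|+r)^2}\;.
\]

\begin{lem}\label{repel}
Let $i,j$ be partners and $f=Dv(p_i)P_i-Dv(p_j)P_j$. Then
\[
|P_i|+|P_j|+|f|\lesssim\kappa(z)\;,\qquad z\cdot f\geq c|z|\kappa(z)\;.
\]
\end{lem}

\begin{proof}
Let $g$ be odd, homogeneous of degree $-1$, and bounded by one on the unit circle. Then $|\psi_r*g|\lesssim1/|z|$ for $|z|\geq4r$. For $|z|\leq4r$ the convolution has gradient $O(r^{-2})$, and it vanishes at the origin. Hence $|\psi_r*g|\lesssim N\kappa$ everywhere.

Applied to $S_u$, this proves the first claim. Applied to $S_u-S_{u'}$, it shows that replacing $p_j$ by $p_i$ everywhere in $f$ changes $f$ by at most $C|w|\kappa(z)$. By \eqref{boot} and \eqref{bilip}, $|w|\lesssim\delta$, which is small.

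For $u=v(p)$ we have
\[
Dv(p)=\sqrt{1-|u|^2}\,(1-u\otimes u)\;,\qquad L(u)S_u=(1-|u|^2)E_u+(u\cdot E_u)u\;.
\]
Consequently $Dv(p)L(u)S_u=(1-|u|^2)^{3/2}E_u$. By \eqref{soliton}, this field has the form $\theta_u(y)\,y$, where $\theta_u$ is even and $\theta_u(y)\geq c|y|^{-2}$. Therefore, with $u=v_i$,
\[
f=\frac2N\int\psi_r(z-y)\,\theta_u(y)\,y\,dy+O(\delta\kappa(z))\;.
\]
The scalar product of the integral with $z$ equals
\[
\frac12\int(z\cdot y)\big(\psi_r(z-y)-\psi_r(z+y)\big)\,\theta_u(y)\,dy\;.
\]
The integrand is non-negative, because $\psi_r$ is radial and non-increasing. So we obtain a lower bound by replacing $\theta_u$ with $c|y|^{-2}$. By Newton's theorem the result is
\[
2\pi c\int_{|y|\leq|z|}\psi_r(y)\,dy\geq\frac{c'|z|^2}{(|z|+r)^2}\;.
\]
This proves the second claim.
\end{proof}

\begin{lem}\label{pair}
If $i,j$ are partners, then
\[
\int_0^t\kappa(z)\,dt'\lesssim d(t)+\int_0^t\big(|e_i|+|e_j|\big)\,dt'\;.
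\]
\end{lem}

\begin{proof}
By \eqref{boot} and \eqref{bilip},
\begin{equation}\label{apriori}
\sup_{[0,t]}\big(|z|+|w|\big)+\int_0^t|\dot w|\,dt'\lesssim\delta\;.
\end{equation}
We write $\dot w=f+e$, where $e=Dv(p_i)(\dot{\bar p}_i+e_i)-Dv(p_j)(\dot{\bar p}_j+e_j)$. Since $F$ is Lipschitz,
\begin{equation}\label{ebound}
|e|\lesssim|e_i|+|e_j|+|z|+|w|+\lambda d\;.
\end{equation}
We separate fast from slow relative motion at the speed $w_0=GN^{-1/2}$. Note that
\begin{equation}\label{w0}
w_0\leq d_0\;,\qquad \frac{w_0\delta}{d_0}=d_0\;,\qquad \frac{\Lambda\delta}{Nw_0^2}=\frac\Lambda G\,d_0\leq d_0\;.
\end{equation}

\emph{Fast motion.} Let $\langle z\rangle=(|z|^2+r^2)^{1/2}$ and $H(z)=\langle z\rangle\log(\langle z\rangle/r)$. For $|z|\leq1$ we have $|\nabla H|\lesssim\Lambda$. The Hessian satisfies
\[
D^2H=\Big(1+\log\frac{\langle z\rangle}r\Big)\Big(\frac1{\langle z\rangle}-\frac{z\otimes z}{\langle z\rangle^3}\Big)+\frac{z\otimes z}{\langle z\rangle^3}\geq\frac1{\langle z\rangle}\;.
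\]
We integrate the time derivative of $\nabla H(z)\cdot w$ and use \eqref{apriori}. This gives
\[
\int_0^t\frac{|w|^2}{\langle z\rangle}\,dt'\lesssim\Lambda\delta\;.
\]
Since $\kappa(z)\leq1/(N\langle z\rangle)$, it follows from \eqref{w0} that for every $\epsilon>0$
\begin{equation}\label{fast}
\int_0^t\kappa(z)\,\one_{\{|w|>\epsilon w_0\}}\,dt'\lesssim\epsilon^{-2}d_0\;.
\end{equation}

\emph{Slow motion.} Choose a smooth function $0\leq\phi\leq1$ which equals one for $|z|\leq d_0$, vanishes for $|z|\geq2d_0$, and satisfies $|\nabla\phi|\lesssim1/d_0$. For $\eta>0$ put
\[
\nu(z)=\frac z{\sqrt{|z|^2+\eta^2}}\;,\qquad h(w)=\frac w{\sqrt{1+|w|^2/w_0^2}}\;,\qquad Q=\phi(z)\,\nu(z)\cdot h(w)\;.
\]
Then $|Q|\leq w_0$ and
\[
\dot Q=\phi\,(D\nu\,w)\cdot h+(\nabla\phi\cdot w)(\nu\cdot h)+\phi\,\nu\cdot Dh\,f+\phi\,\nu\cdot Dh\,e\;.
\]
The first term is non-negative, because $D\nu\geq0$ and $h$ is a positive multiple of $w$. The second term has modulus at most $Cw_0\delta/d_0=Cd_0$.

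For the third term, note that $|Dh-1|\lesssim\min\{1,|w|^2/w_0^2\}$. By Lemma \ref{repel}, there is a constant $\epsilon>0$ such that
\[
\nu\cdot Dh\,f\geq c|\nu|\kappa(z)-C\kappa(z)\one_{\{|w|>\epsilon w_0\}}\;.
\]
For the fourth term we use $|Dh|\leq(1+|w|^2/w_0^2)^{-1/2}$. This gives $\phi|Dh|(|z|+|w|)\leq2d_0+w_0$. By \eqref{ebound}, the fourth term has modulus at most $C(|e_i|+|e_j|+\lambda d)$.

We integrate $\dot Q$ over $[0,t]$, apply \eqref{fast}, and let $\eta\to0$. Since $|\nu|\kappa\to\kappa$, we obtain
\[
\int_0^t\phi(z)\kappa(z)\,dt'\lesssim d(t)+\int_0^t\big(|e_i|+|e_j|\big)\,dt'\;.
\]
Finally, $(1-\phi)\kappa\leq1/(Nd_0)\leq d_0$.
\end{proof}

\paragraph{Proof of Lemma \ref{main}.}
Let $X\notin\A\cup\B\cup\C$. By Lemmas \ref{error}, \ref{repel} and \ref{pair}, there is a constant $C_*$, independent of $M$, such that for all $i$ and all $t\leq t_*$
\[
W_i(t)\leq\int_0^t\big(|e_i|+|P_i|\big)\,dt'\leq C_*\Big(\frac\Lambda\lambda+1\Big)d(t)
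=C_*\Big(\frac1{M^2}+\frac1\lambda\Big)\lambda d(t)\;.
\]
Choose $M\geq1$ with $M^2\geq4C_*$. For large $N$ we also have $\lambda\geq4C_*$, and hence $J_{t_*}\leq1/2$. The process $J_t$ is continuous and starts at zero, so $t_*=T$ and $J_T\leq1/2$. Lemma \ref{prob} completes the proof. \qed

\section{Proof of Theorem \ref{thm2}}

We keep the notation of Section \ref{s2} and fix $t$ and $U$. Since $\Delta\lesssim1/d_0$, inequality \eqref{bern} and Markov's inequality show that
\begin{equation}\label{deltaL2}
\|\Delta(t,\cdot)\|_{L^2(U)}\leq(C_0+1)\,d
\end{equation}
outside a set of probability at most $1/N$. Assume that \eqref{deltaL2} holds and that $X\notin\A\cup\B\cup\C$, so that $t_*=T$. By \eqref{rep}, \eqref{point} and Lemma \ref{far}, for almost every $y$
\begin{align*}
|F^N-F|(t,y)\lesssim{}&\Delta(t,y)+(\Lambda+\lambda)d
+\frac1N\sum_j\frac{\one_{\{|y-\bar q_j|\leq4d\}}}{|y-q_j|+r}\\
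&+\frac1N\sum_j\big(\chi_r*|\FF_j^{\mathrm{rad}}|\big)(t,y)\;.
\end{align*}

By \eqref{count}, at most $CNd^2$ terms of the first sum are non-zero at any point. Each term has squared $L^2$ norm at most $C\Lambda$. By the Cauchy--Schwarz inequality, the first sum, including its factor $1/N$, has $L^2$ norm at most $Cd\sqrt\Lambda$.

In $\FF_j^{\mathrm{rad}}$ we change variables from $|\zeta|$ to the retarded time $s$. Differentiating $\zeta^2=(t-s)^2-|y-q_j(s)|^2$ gives
\[
\frac{|d\zeta|}R=(1-n\cdot v_j(s))\,\frac{|ds|}{|\zeta|}\;.
\]
Let $\Gamma_\tau(y)=(\tau^2-|y|^2)^{-1/2}$ for $|y|<\tau$, and $\Gamma_\tau(y)=0$ otherwise. Then
\[
|\FF_j^{\mathrm{rad}}(t,y)|\lesssim\int_0^t|\dot v_j-\bar a_j|(s)\;\Gamma_{t-s}(y-q_j(s))\,ds\;.
\]
The Fourier transform of $\Gamma_\tau$ is $2\pi\sin(\tau|\xi|)/|\xi|$. So Plancherel's theorem gives $\|\chi_r*\Gamma_\tau\|_{L^2}^2\lesssim\Lambda$ for $\tau\leq T$. By Minkowski's inequality and \eqref{boot}, the second sum, including its factor $1/N$, has $L^2$ norm at most $C\lambda d\sqrt\Lambda$.

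Since $\sqrt\Lambda\leq\lambda$, we conclude that
\[
\|F^N(t)-F(t)\|_{L^2(U)}\leq C\lambda^2d(T)\leq\delta=G^3N^{-1/2}\;.
\]
The excluded initial data have probability at most $CG^{24}/N$. \qed

\section{Proof of Corollary \ref{cor1}}

The first $m$ components of $\Psi^N_t(X)$ and of $\Phi^N_t(X)$ have the laws $K^{(m)}_t$ and $k_t^{\otimes m}$. Let $g$ be a $1$-Lipschitz function on $\R^{4m}$ with $|g|\leq1$. Outside the event in Theorem \ref{thm1}, the values of $g$ at these two vectors differ by at most $\sqrt m\,N^{-1/2}e^{C_1\sqrt\Lambda}$. On that event they differ by at most $2$. Taking expectations gives
\[
\Big|\int g\,dK_t^{(m)}-\int g\,dk_t^{\otimes m}\Big|\leq\big(\sqrt m\,N^{-1/2}+2N^{-1}\big)e^{C_1\sqrt\Lambda}\;,
\]
which implies the claim. \qed

\end{document}
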